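# The conformal connection on the spinor bundle of loop space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the conformal connection on the spinor bundle of the loop space of a string manifold, a structure proposed by Stolz and Teichner. It assigns to a conformal spin surface in the manifold a vector in the spinor bundle over its boundary, and it obeys gluing laws along circles and, through Connes fusion, along intervals. We prove for real vector bundles of every rank that the string condition is equivalent to the existence of a fusion product, to the existence of a conformal connection, and to the existence of a compatible pair of both.

## Introduction

The loop space $LX$ of a spin manifold $X$ can carry a spinor bundle even when $X$ is not string. In their draft [ST1], Stolz and Teichner proposed two further structures on this bundle that should reflect the string condition: a *fusion product* and a *conformal connection*.

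The first is by now well understood. Kristel and Waldorf [KW] constructed a fusion product from a string structure. Ludewig [L, Thm. B] proved that an oriented Riemannian manifold of dimension $d\ge5$ has a spinor bundle with fusion product if and only if it is string. The construction of the conformal connection is left open in [L]. We carry it out here, and show that this structure also detects the string condition.

**The conformal connection.** We replace $TX$ by any Euclidean vector bundle $E$ with metric connection. We call $E$ *string* if it has an orientation and a spin structure with $\frac12p_1(E)=0$.

Let $\mathfrak S$ be a spinor bundle for $E$ over $LX$. A conformal spin surface $\Sigma$ has a Pfaffian line $\mathrm{Pf}(\Sigma)$, which records the conformal anomaly of $d$ free fermions and does not involve $X$. The following notions are made precise in §3.1.

**Definition.** A *conformal connection* assigns to each smooth map $\phi:\Sigma\to X$ a linear map
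$$V(\Sigma,\phi):\mathrm{Pf}(\Sigma)\longrightarrow\mathfrak S(\partial\phi)$$
onto the vacuum line of the Dirac operator twisted by $\phi^*E$, multiplicatively under gluing along circles. It is *compatible* with a fusion product if attaching a bigon along a boundary interval is implemented by a bounded operator that is localized in that interval and commutes with fusion.

**Theorem A.** *Let $E$ be a Euclidean vector bundle of rank $d\ge1$ with metric connection over a manifold $X$. The following are equivalent.*

- *(a) $E$ is string.*
- *(b) There is a spinor bundle for $E$ with a fusion product.*
- *(c) There is a spinor bundle for $E$ with a conformal connection.*
- *(d) There is a spinor bundle for $E$ with a fusion product and a compatible conformal connection.*

Ludewig's theorem is the equivalence of (a) and (b) for oriented tangent bundles with $d\ge5$. Removing these hypotheses is the smaller part of our work. The main new assertions are (a)$\Rightarrow$(d) and (c)$\Rightarrow$(a). The former has the following refinement.

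**Theorem B.** *Let $E$ be spin of rank $d\ge3$. A geometric string structure on $E$ determines, up to isomorphism, a spinor bundle $\mathfrak S$ with a fusion product and a compatible conformal connection $V$. The isomorphism class of the geometric string structure can be recovered from $(\mathfrak S,V)$.*

**The method.** After choosing a frame of $\phi^*E$, we define $V$ as a product of two factors. One is a vacuum vector of free fermions in a background gauge field, normalized by a Ward identity. The other is the surface holonomy of the string structure. Their gauge anomalies cancel in the interior of $\Sigma$. What remains on the boundary is a differential equation, from which we also obtain the spinor bundle, its fusion product and the operators of bigons.

**Earlier work.** For closed surfaces, Bunke [Bu] proved that a geometric string structure trivializes the relative Pfaffian line bundle. The theory with boundary is outlined in [ST1, ST2]. Gluing of free fermions is due to Segal [Se] and is developed in [T, LR]; see [MS] for gauge fields. Loop space descriptions of string structures by principal bundles are given in [KM, W2].

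We borrow several ideas. The Cauchy transform and the irreducibility argument in §2 follow Tener [T]. Our Ward identity is the infinitesimal Polyakov–Wiegmann formula [PW]. The use of an energy inequality [FH] to integrate partially thin annuli follows Henriques and Tener [HT], who treat the Virasoro algebra.

**Further discussion.** The definitions in §3.1 are our way of making the proposal of [ST1] precise in the framework of [L]. As in [L], all circles carry the bounding spin structure. Gluing along intervals is proved for bigons with cusps, and we do not treat corners of positive angle. Conformal connections are not unique, since one may multiply $V$ by $\exp(-\int|d\phi|^2)$, and we do not classify them.

## 0. Preliminaries on free fermions

In this section we fix conventions and solve the evolution equation used throughout. Tensor products are graded.

### 0.1 Fock space and currents

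Let $\mathbb S$ be the bounding spinor bundle of $S^1$. We view $H=L^2(S^1,\mathbb S\otimes\mathbb C^d)$ as a space of antiperiodic functions, with bilinear form $(f,g)=\int f^Tg\,d\theta$. Let $\Pi^\pm$ be the projection onto the span $H^\pm$ of the modes $e^{ij\theta}$ with $j\in\mathbb Z+\frac12$ and $\pm j>0$. The Fock space $\mathfrak F$ of $H^+$ has a vacuum $\Omega$ and an irreducible Clifford action with
$$c(f)c(g)+c(g)c(f)=-2(f,g),\qquad c(f)^*=-c(\bar f),\qquad c(H^-)\Omega=0 .$$
Let $N$ be the energy operator. Let $\mathfrak F^\infty$ be the Fréchet space defined by the norms $\|\psi\|_k=\|(1+N)^k\psi\|$.

Put $\mathfrak g=\mathfrak{so}(d)$ and $\kappa(\xi,\eta)=\frac1{4\pi i}\operatorname{tr}(\xi\eta)$. For smooth $u:S^1\to\mathbb C$ and $\eta:S^1\to\mathfrak g_{\mathbb C}$, set
$$K_{u,\eta}=u\partial_\theta+\tfrac12u'+\eta .$$
We use the following standard facts [GW, PS]. Normal ordering assigns to $K=K_{u,\eta}$ an even operator $\rho(K)$ on $\mathfrak F^\infty$, characterized by
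$$[\rho(K),c(f)]=c(Kf),\qquad\langle\Omega,\rho(K)\Omega\rangle=0 .$$
Its formal adjoint is $\rho(K^*)$. It satisfies $\|\rho(K)\psi\|_k\le C_k(K)\|\psi\|_{k+1}$ for continuous seminorms $C_k$, and $[N,\rho(K)]=\rho([-i\partial_\theta,K])$. For $\xi:S^1\to\mathfrak g_{\mathbb C}$,
$$[\rho(K_{u,\eta}),\rho(\xi)]=\rho(u\xi'+[\eta,\xi])+\int\kappa(\eta,\xi')\,d\theta. \tag{0.1}$$

### 0.2 An evolution equation

**Lemma 0.1.** *Let $v=\operatorname{Im}u\ge0$, let $\alpha,\beta:S^1\to\mathfrak g$ be smooth, and put $K=K_{u,u\alpha-\beta}$. Then*
$$\operatorname{Re}\langle\psi,\rho(K)\psi\rangle\le C\|\psi\|^2\qquad(\psi\in\mathfrak F^\infty),$$
*where $C$ depends only on $d$ and on bounds for $\|v\|_{C^2}$ and $\|\alpha\|_\infty$.*

*Proof.* The function $k=\sqrt v$ is Lipschitz, because $(v')^2\le2\|v''\|_\infty v$. With $D=-i(\partial_\theta+\alpha)$ we have $\frac12(K+K^*)=-kDk$ as quadratic forms.

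The operator $D$ is self-adjoint and anticommutes with conjugation. Multiplication by $e^{i\theta}$ shifts its eigenvalues by one. So $D$ has an orthonormal eigenbasis $e^{ij\theta}w_l$, where $j\in\mathbb Z+\frac12$ and $1\le l\le d$, with eigenvalues $j+\mu_l$ and $|\mu_l|\le\frac12$. The eigenvalue equation bounds the periodic functions $w_l$ in $C^1$.

Let $e_n$ be the members of this basis with eigenvalue $\lambda_n>0$. As forms on trigonometric polynomials,
$$kDk=\sum_n\lambda_nR(ke_n),\qquad R(w)f=\langle w,f\rangle w-\langle\bar w,f\rangle\bar w .$$
By the Clifford relations, the normal ordered quantization of $R(w)$ is $\frac12c(w)c(w)^*-\|\Pi^-w\|^2$. A matrix element of a normal ordered operator between finite energy vectors involves only finitely many Fourier matrix elements. Hence, on such vectors,
$$-\rho(kDk)\le\sum_n\lambda_n\|\Pi^-(ke_n)\|^2\le\sum_l\sum_{j>0}(j+\tfrac12)\|\Pi^-(e^{ij\theta}kw_l)\|^2\le C'\sum_l\|kw_l\|_{H^1}^2 .$$
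Finite energy vectors are dense in $\mathfrak F^\infty$. $\square$

**Proposition 0.2.** *Let $u,\alpha,\beta$ be as in Lemma 0.1 and depend smoothly on $t\in[0,1]$. Then $\dot\psi=\rho(K)\psi$ has a unique smooth solution in $\mathfrak F^\infty$ for each initial value in $\mathfrak F^\infty$. Solutions depend continuously on the coefficients and smoothly on parameters. The solution operator $U$ is even and bounded on $\mathfrak F$, and it is unitary if $u$ is real. If $f$ is smooth and $\dot f=Kf$, then $Uc(f_0)=c(f_1)U$.*

*Proof.* Lemma 0.1 and Grönwall's inequality give uniqueness and boundedness. For existence, let $P_n$ be the projection onto energies at most $n$, and solve $\dot\psi_n=P_n\rho(K)\psi_n$ with $\psi_n(0)=P_n\psi(0)$. We have
$$(1+N)^k\rho(K)=\sum_l\tbinom kl\,\rho\big(\operatorname{ad}(-i\partial_\theta)^lK\big)(1+N)^{k-l}.$$
Apply Lemma 0.1 to the term $l=0$ and the energy bound to the others. This gives $\frac d{dt}\|\psi_n\|_k^2\le C_k\|\psi_n\|_k^2$, uniformly in $n$. As $N$ has compact resolvent, the Arzelà–Ascoli theorem yields a subsequence converging in all norms to a solution.

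The constants are locally uniform in the coefficients, so Duhamel's formula gives the assertions on dependence. For real $u$, the norm is conserved and the equation can be solved backwards. Finally, $c(f_t)\psi_t$ is a solution whenever $\psi_t$ is. $\square$

### 0.3 Connes fusion

For a manifold $M$, let $PM$ consist of the smooth paths $[0,\pi]\to M$ that are flat at both ends. Let $PM^{[k]}$ consist of $k$-tuples of such paths with common end points. The loop $\gamma_{ij}=\gamma_i\circledast\gamma_j$ follows $\gamma_j$ on $[0,\pi]$ and returns along $\gamma_i$.

Let $\mathcal A_0$ be the von Neumann algebra generated by the $c(f)$ with $f$ supported in $[0,\pi]$. We need the following facts from [L, §§2.2, 2.4].

- The super commutant of $\mathcal A_0$ is generated by the $c(f)$ with $f$ supported in $[\pi,2\pi]$. This is *twisted duality*.
- $\mathfrak F$ is the standard bimodule $L^2(\mathcal A_0)$. Up to the Klein transformation, its modular conjugation $J$ is the second quantization of complex conjugation composed with the reflection $\theta\mapsto-\theta$.
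- For $g\in P\mathrm{SO}(d)$, the canonical implementation $L^2(g)$ implements $g\circledast g$, commutes with $J$ and is continuous in $g$.
- Let $\Upsilon_0:\mathfrak F\boxtimes\mathfrak F\to\mathfrak F$ be the unitor. If $U_{ij}$ are even implementers of $g_{ij}$, then
$$\Upsilon_0(U_{23}\boxtimes U_{12})\Upsilon_0^*=U_{23}\,L^2(g_2)^*\,U_{12}. \tag{0.2}$$

**Lemma 0.3.** *Let $(\eta_1,\eta_2,\eta_3)$ be a smooth path in $P\mathfrak g^{[3]}$. Let $\dot g_i=\eta_ig_i$ with $g_i(0)=1$, and let $U_{ij}$ be the evolution generated by $\rho(\eta_{ij})$. Then $U_{22}=L^2(g_2)$ and $\Upsilon_0(U_{23}\boxtimes U_{12})=U_{13}\Upsilon_0$.*

*Proof.* By Proposition 0.2, $U_{ij}$ implements $g_{ij}$. The characterization of $\rho$ shows that $J$ commutes with $\rho(\eta_{22})$, hence with $U_{22}$. So $U_{22}$ and $L^2(g_2)$ differ by a real phase, which is $1$ by continuity.

The operator $R=U_{23}U_{22}^*$ is even and acts trivially on the lower half circle, so $R\in\mathcal A_0$. The function $\eta_{12}-\eta_{22}$ is supported on the lower half circle. The unitary group generated by $\rho(\eta_{12}-\eta_{22})$ therefore commutes with $R$, and so does its generator. Thus
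$$\tfrac d{dt}(RU_{12})=\rho(\eta_{23}+\eta_{12}-\eta_{22})RU_{12}=\rho(\eta_{13})RU_{12}.$$
Hence $RU_{12}=U_{13}$, and (0.2) finishes the proof. $\square$

## 1. The spinor bundle and its fusion product

In this section we build the spinor bundle from a differential character, in a form adapted to surfaces.

### 1.1 Definitions

We recall the definitions of [L]. For $\gamma\in LX$, the Clifford algebra of $L^2(S^1,\mathbb S\otimes\gamma^*E_{\mathbb C})$ has a canonical von Neumann completion $\mathcal C_\gamma$. A *spinor bundle* is a continuous bundle $\mathfrak S$ of irreducible super $\mathcal C$-modules. If $\gamma^*E$ is not orientable, then $\mathcal C_\gamma$ is a super factor of odd kind [L2], and $\mathfrak S_\gamma$ has an odd unitary self-intertwiner.

A path $\gamma\in PX$ has an algebra $\mathcal A_\gamma\cong\mathcal A_0$, and $\mathfrak S_{\gamma_{12}}$ is an $\mathcal A_{\gamma_2}$-$\mathcal A_{\gamma_1}$-bimodule. A *fusion product* is a continuous, associative family of even unitary bimodule isomorphisms
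$$\Upsilon:\mathfrak S_{\gamma_{23}}\boxtimes_{\mathcal A_{\gamma_2}}\mathfrak S_{\gamma_{12}}\longrightarrow\mathfrak S_{\gamma_{13}} .$$

If $E$ is oriented, a loop $s$ of oriented frames over $\gamma$ gives
$$\mathfrak S_\gamma=\mathfrak F\otimes\mathfrak T_s,\qquad\mathfrak T_s=\underline{\mathrm{Hom}}(\mathfrak F,\mathfrak S_\gamma).$$
The $\mathfrak T_s$ form a super line bundle. In frames with common end points, a fusion product has the form $\Upsilon_0\otimes\tau$, with an even associative unitary $\tau:\mathfrak T_{s_{23}}\otimes\mathfrak T_{s_{12}}\to\mathfrak T_{s_{13}}$.

Write $\mathfrak F^{(k)}$ for the Fock space in rank $k$. Then $\mathfrak S\otimes\mathfrak F^{(k)}$ is a spinor bundle for $E\oplus\mathbb R^k$.

**Lemma 1.1.** *Let $d\ge2$, and let $Q$ be a spin structure on $E$ such that $\mathfrak T$ is even over $LQ$. Then fusion products on $\mathfrak S$ correspond bijectively to fusion products on $\mathfrak S\otimes\mathfrak F^{(k)}$.*

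*Proof.* Since $\mathrm{Spin}(d)$ is connected, every triple of paths lifts to $PQ^{[3]}$. In these frames both bundles have the same $\mathfrak T$. A continuous associative $\tau$ defines a fusion product exactly when $\Upsilon_0\otimes\tau$ is independent of the lift. This means that $\tau$ is equivariant for the operation (0.2) on implementers. Stabilization replaces an implementer $U$ by $U\otimes1$. By Lemma 0.3 it also replaces $L^2(g)$ by $L^2(g)\otimes1$. So the condition on $\tau$ is the same for both bundles. $\square$

### 1.2 Geometric string structures

For the rest of §1, let $d\ge3$ and $G=\mathrm{Spin}(d)$. Let $\pi:Q\to X$ be a spin structure on $E$, with connection form $\omega$ and curvature $F$. The form
$$\mathrm{CS}=\tfrac12\kappa(\omega\wedge d\omega)+\tfrac16\kappa(\omega\wedge[\omega\wedge\omega])$$
has differential $\frac12\kappa(F\wedge F)$, which represents $2\pi i\cdot\frac12p_1(E)$.

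**Definition 1.2.** A *geometric string structure* consists of a form $h\in\Omega^3(X;i\mathbb R)$ and a homomorphism $b:C_2(Q)\to\mathrm U(1)$ on smooth singular chains, such that
$$b(\partial z)=\exp\int_z\Theta\quad\text{for all }z\in C_3(Q),\qquad\Theta=\mathrm{CS}-\pi^*h .$$
Its *isomorphism class* is the restriction of $b$ to cycles.

This is the description by differential characters; see [Be] for the comparison with the bundle 2-gerbe definition of [W1].

Such a structure exists if $\frac12p_1(E)=0$. Indeed, the Cheeger–Simons refinement of $\frac12p_1(E)$ is then given by a global form $h$, while its pullback to $Q$ is given by $\mathrm{CS}$ [CS]. So $\Theta$ is closed with periods in $2\pi i\mathbb Z$, and is the curvature of a character on $2$-cycles. The character extends to chains because $\mathrm U(1)$ is divisible.

For the vertical vector field $\xi^\sharp$ generated by $\xi\in\mathfrak g$, one has
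$$\iota_{\xi^\sharp}\Theta=\tfrac12\kappa(\xi,d\omega). \tag{1.1}$$

Let $\Sigma$ be a compact oriented surface with parametrized boundary. A boundary circle is *incoming* if its parametrization agrees with the boundary orientation, and *outgoing* otherwise. Represent each circle by the difference of its two half circles, both parametrized by $[0,\pi]$ as in $\circledast$. For $s:\Sigma\to Q$, let $b(s)$ be the value of $b$ on the image of a fundamental chain with this boundary. Two such chains differ by a boundary in $\Sigma$, and $s^*\Theta=0$. So $b(s)$ is well defined, and it is multiplicative under gluing.

We use the usual transgression of $b$ to a Hermitian line bundle $\mathfrak T\to LQ$ with connection $\nabla$ (compare [Br]). Each fibre is $\mathbb C$. Parallel transport along a path $s_t$ is multiplication by the value of $b$ on the cylinder, oriented by $d\theta\wedge dt$. Radial transport in charts gives local trivializations. Their transition functions are locally exponentials of integrals of $\Theta$, hence smooth.

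We regard $b(s)$ as an element of $\bigotimes_{\rm out}\mathfrak T\otimes\bigotimes_{\rm in}\mathfrak T^*$. Stokes' theorem gives
$$[\nabla_t,\nabla_r]=\int\Theta(\partial_\theta,\partial_t,\partial_r)\,d\theta,\qquad\nabla_r\,b(s_r)=\Big(\int_\Sigma\iota_{\partial_r}\Theta\Big)\,b(s_r). \tag{1.2}$$

Over $PQ^{[3]}$, multiplication of complex numbers is an associative map $\tau:\mathfrak T_{s_{23}}\otimes\mathfrak T_{s_{12}}\to\mathfrak T_{s_{13}}$. The cylinder swept out by $s_{ij}$ is the difference of the squares swept out by $s_j$ and $s_i$. Hence $\tau$ is parallel, and in particular smooth.

### 1.3 The transport equation

Let $s_t$ be a smooth path in $LQ$, and write $s^*\omega=A_\theta\,d\theta+A_t\,dt$. Given $u(t,\theta)$ with $\operatorname{Im}u\ge0$, define on sections of $\mathfrak F^\infty\otimes\mathfrak T$
$$\mathcal D_t=\nabla_t-\rho(K_{u,\eta})-\tfrac12\int\kappa(\eta,A_\theta)\,d\theta,\qquad\eta=uA_\theta-A_t. \tag{1.3}$$
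By Proposition 0.2, the equation $\mathcal D_t\psi=0$ defines a bounded operator from $\mathfrak F\otimes\mathfrak T_{s_0}$ to $\mathfrak F\otimes\mathfrak T_{s_1}$. We call it the *transport*.

**Lemma 1.3.** *Let $s$ depend on a second parameter $r$, with $\partial_rs$ vertical and $u$ independent of $r$. Let $\mathcal D_r$ be the operator (1.3) in the $r$-direction, with $u=0$. Then $[\mathcal D_t,\mathcal D_r]=0$.*

*Proof.* Put $\xi=-\omega(\partial_rs)$, so that $\mathcal D_r=\nabla_r-\rho(\xi)-\frac12\int\kappa(\xi,A_\theta)d\theta$. Since the curvature is horizontal,
$$\partial_rA_\theta=-\xi'+[\xi,A_\theta],\qquad\partial_r\eta=\partial_t\xi-u\xi'+[\xi,\eta].$$
By (0.1), the terms involving $\rho$ cancel in the commutator. What remains is
$$\begin{aligned}&[\nabla_t,\nabla_r]+\int\Big(-\tfrac12\partial_t\kappa(\xi,A_\theta)+\tfrac12\partial_r\kappa(\eta,A_\theta)+\kappa(\eta,\xi')\Big)d\theta\\&\qquad=[\nabla_t,\nabla_r]-\tfrac12\int\kappa(\xi,\partial_tA_\theta-\partial_\theta A_t)\,d\theta .\end{aligned}$$
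This vanishes by (1.1) and (1.2). $\square$

The fibres of $LQ\to LX$ are torsors for $LG$, which is connected and simply connected. By Lemma 1.3, the transport with $u=0$ along a vertical path from $s$ to $sg^{-1}$ depends only on its end points. It is unitary, and it implements $g$ by Proposition 0.2.

We define $\mathfrak S_\gamma$ by identifying the spaces $\mathfrak F\otimes\mathfrak T_s$, for all $s$ over $\gamma$, by these unitaries. The Clifford action descends. Local sections of $LQ$ and $\mathfrak T$ give trivializations with strongly continuous transition functions. Thus $\mathfrak S$ is a spinor bundle.

Any two lifts of a path $\gamma_t$ in $LX$ are homotopic through lifts, because $G$ is $2$-connected. By Lemma 1.3, transport therefore descends to bounded even operators
$$Y(u,\gamma):\mathfrak S_{\gamma_0}\longrightarrow\mathfrak S_{\gamma_1},$$
which are unitary for real $u$.

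### 1.4 The fusion product

**Proposition 1.4.** *The maps $\Upsilon_0\otimes\tau$ define a fusion product $\Upsilon$ on $\mathfrak S$. It has the following properties.*

*(F1) For each smooth path in $PX^{[3]}$,*
$$\Upsilon\circ\big(Y(0,\gamma_{23})\boxtimes Y(0,\gamma_{12})\big)=Y(0,\gamma_{13})\circ\Upsilon .$$

*(F2) Suppose that only $\gamma_3$ depends on $t$ and that $u$ is supported in $[0,\pi]$. Then $Y(u,\gamma_{i3})$ commutes with the right action of $\mathcal A_{\gamma_i}$ for $i=1,2$, and*
$$\Upsilon\circ\big(Y(u,\gamma_{23})\boxtimes1\big)=Y(u,\gamma_{13})\circ\Upsilon .$$
*The mirror statement holds if only $\gamma_1$ depends on $t$ and $u$ is supported in $[\pi,2\pi]$.*

*Proof.* Consider transport with $u=0$ along any smooth path in $PQ^{[3]}$. The Fock space factors commute with $\Upsilon_0$ by Lemma 0.3, and $\tau$ is parallel. The scalar term of (1.3) for $s_{ij}$ is an integral over $s_j$ minus the same integral over $s_i$, so it is additive. Hence transport commutes with $\Upsilon_0\otimes\tau$.

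The lifts of a triple of paths form a torsor for the connected group $PG^{[3]}$. The case of vertical paths thus shows that $\Upsilon$ is well defined. It is continuous and associative because $\Upsilon_0$ and $\tau$ are. The general case gives (F1).

For (F2), choose lifts with $s_1,s_2$ independent of $t$. Then $u$ and $\eta$ are supported in $[0,\pi]$. The evolution $y$ of $\rho(K_{u,\eta})$ and the scalar term are the same for $s_{13}$ and $s_{23}$. By Proposition 0.2, $y$ commutes with $c(f)$ for smooth $f$ supported in $(\pi,2\pi)$. It is bounded and even, so $y\in\mathcal A_0$ by twisted duality. As $\Upsilon_0$ is a bimodule map, $\Upsilon_0(y\boxtimes1)=y\Upsilon_0$. In the mirror case, $y$ is right multiplication by an element of $\mathcal A_0$, and the same argument applies. $\square$

## 2. Vacuum vectors in a gauge field

In this section we choose a vector in the vacuum line of each twisted Dirac operator. We then determine its behaviour under gluing, gauge transformations and motions of the boundary. The manifold $X$ plays no role here.

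### 2.1 Vacuum lines

A *spin surface* is a compact connected Riemann surface $\Sigma$ with smooth parametrized boundary and a holomorphic square root $\mathbb S_\Sigma$ of its canonical bundle. Along each boundary circle, $\mathbb S_\Sigma$ is identified with the complexification of $\mathbb S$, so that sections restrict as half-densities. For example, the boundary of the half cylinder $\{\theta+ix:x\le0\}$ is outgoing, and bounded holomorphic sections have boundary values in $H^-$.

Let $H_\Sigma$ be the sum of one copy of $H$ for each boundary circle, with bilinear form $-\int_{\partial\Sigma}f^Tg$. Put
$$\mathfrak F_\Sigma=\bigotimes_{\rm out}\mathfrak F\otimes\bigotimes_{\rm in}\mathfrak F^* ,$$
where $c$ and $\rho$ act contragrediently on $\mathfrak F^*$. This is the Fock module of $H_\Sigma$ whose vacuum is annihilated by $H_\Sigma^-=\bigoplus_{\rm out}H^-\oplus\bigoplus_{\rm in}H^+$. We write $\rho_\Sigma$ for the total action and define $\mathfrak F_\Sigma^\infty$ by the total energy. For $\xi,\nu:\Sigma\to\mathfrak g_{\mathbb C}$, equation (0.1) and Stokes' theorem give
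$$[\rho_\Sigma(\xi),\rho_\Sigma(\nu)]=\rho_\Sigma([\xi,\nu])-\int_\Sigma\kappa(d\xi\wedge d\nu). \tag{2.1}$$

Assume $\partial\Sigma\ne\emptyset$, and let $a\in\Omega^{0,1}(\Sigma,\mathfrak g_{\mathbb C})$. Let $L(a)\subset H_\Sigma$ be the closure of the boundary values of smooth solutions of $(\bar\partial+a)f=0$ in $\mathbb S_\Sigma\otimes\mathbb C^d$. Let $\mathrm{Vac}(\Sigma,a)\subset\mathfrak F_\Sigma$ be the space annihilated by $L(a)$. In a *smooth family*, the complex structure, the boundary parametrizations and $a$ depend smoothly on finitely many parameters.

**Lemma 2.1.** *The space $L(a)$ is a Lagrangian, and $\mathrm{Vac}(\Sigma,a)$ is a homogeneous line in $\mathfrak F_\Sigma^\infty$. Locally in a smooth family, this line has a nowhere vanishing smooth section with values in $\mathfrak F^\infty_\Sigma$. Moreover, a dense subspace of $L(a)$ is spanned by solutions that are defined near $\Sigma$ and extend to smooth families of solutions.*

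*Proof.* Cap off $\Sigma$ to a closed spin surface, extend $a$, and choose a disc $D_0$ disjoint from $\Sigma$. The operator $\bar\partial+a$ is skew-symmetric, so it has index zero. By unique continuation, elements of its kernel and of the dual of its cokernel are determined by their restrictions to $D_0$. It therefore becomes invertible after adding a finite rank smoothing operator supported in $D_0\times D_0$. It stays invertible for nearby parameters.

Let $\mathcal G(z,w)$ be the kernel of the inverse. Outside $D_0$ and off the diagonal, it solves the equation in each variable. In holomorphic coordinates and frames, it is a constant multiple of $(z-w)^{-1}$ plus a holomorphic function. Such coordinates and frames can be chosen smoothly in the parameters [AB], and then the holomorphic part is smooth in them too.

For $g\in H_\Sigma$, let $Bg$ be the boundary value from inside of the Cauchy integral $\int_{\partial\Sigma}\mathcal G(z,w)g(w)$, normalized so that Cauchy's formula holds. By the Plemelj formula, $B$ is half the identity plus a principal value integral. In the boundary parameter, its kernel is $\pm\frac1{2\pi i}(\theta'-\theta)^{-1}$ plus a smooth function. The sign is that of the half cylinder. So $B$ differs from the orthogonal projection onto $H^-_\Sigma$ by a smooth family of smoothing operators.

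By Cauchy's formula, $B$ is an idempotent with range $L(a)$. The orthogonal projection onto $L(a)$ is $B(1+B-B^*)^{-1}$. It too differs from the projection onto $H_\Sigma^-$ by a smooth family of smoothing operators.

Stokes' theorem shows that $L(a)$ is isotropic. Let $\mathcal N\subset L(a)$ be spanned by the rows of $\mathcal G(z,\cdot)$ for $z\notin\Sigma\cup D_0$. If $g$ annihilates $\mathcal N$, its Cauchy integral vanishes outside $\Sigma\cup D_0$, and the jump relation gives $g=Bg\in L(a)$. Hence $L(a)$ is its own annihilator, and $\mathcal N$ is dense in it.

The Shale–Stinespring criterion now shows that $\mathrm{Vac}(\Sigma,a)$ is a homogeneous line. After finitely many reflections in Fourier modes, $L(a)$ is the graph of a smoothing operator over $H^-_\Sigma$, for all parameters near a given one. The vacuum line is then spanned by $\exp(\zeta)\Omega$, where the two-particle vector $\zeta$ has rapidly decreasing coefficients. The map $\zeta\mapsto\exp(\zeta)\Omega$ is entire and commutes with $e^{itN}$. It therefore takes smooth families of such $\zeta$ to smooth families in $\mathfrak F_\Sigma^\infty$. $\square$

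For $\xi:\Sigma\to\mathfrak g_{\mathbb C}$, put $\delta_\xi a=-\bar\partial\xi+[\xi,a]$. We consider two kinds of one-parameter families.

- In a *gauge family*, $\Sigma$ is fixed and $\dot a=\delta_\xi a$. We put $K=\xi|_{\partial\Sigma}$.
- In a *boundary motion*, $a$ is fixed on a larger surface. The subsurfaces $\Sigma_t$ differ in one boundary circle $z_t$, with $\partial_tz=u\,\partial_\theta z$. Here $W=\partial_t-u\partial_\theta$ is mapped to a vector of type $(0,1)$. We put $\eta=-a(W)$, and $K=K_{u,\eta}$ on the moving circle.

**Lemma 2.2.** *In both cases, if $\Psi_t$ is a smooth section of the vacuum lines, then so is $\dot\Psi-\rho_\Sigma(K)\Psi$.*

*Proof.* Let $g_t$ be the boundary values of a family of solutions $f_t$ as in Lemma 2.1. In a gauge family, $\dot f-\xi f$ is again a solution. In a boundary motion we may take $f$ fixed, and the chain rule gives $\dot g=K_{u,\eta}g$ on the moving circle. In both cases $\dot g-Kg\in L(a)$. Differentiating $c(g)\Psi=0$ gives $c(g)(\dot\Psi-\rho_\Sigma(K)\Psi)=0$, and these $g$ span a dense subspace of $L(a)$. $\square$

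### 2.2 The Pfaffian line

For $\partial\Sigma\neq\emptyset$, define $\mathrm{Pf}(\Sigma)=\mathrm{Vac}(\Sigma,0)$.

A *cut* of $\Sigma$ is a decomposition into two spin surfaces $\Sigma_1,\Sigma_2$ along parametrized interior circles. Each circle is outgoing for one piece and incoming for the other. Contraction over these circles is a bounded bilinear map $\circ:\mathfrak F_{\Sigma_2}\times\mathfrak F_{\Sigma_1}\to\mathfrak F_\Sigma$, and it is continuous on smooth vectors. The actions of $c$ and $\rho$ on the two sides of a cut circle cancel under contraction. In particular, contraction maps vacuum vectors to vacuum vectors. Decompositions into more pieces are obtained by iteration, and a non-separating circle is treated by cutting along two parallel copies.

**Lemma 2.3.** *If $\partial\Sigma\ne\emptyset$, contraction is an isomorphism $\mathrm{Pf}(\Sigma_2)\otimes\mathrm{Pf}(\Sigma_1)\to\mathrm{Pf}(\Sigma)$.*

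*Proof.* Say that $\Sigma_2$ has a boundary circle outside the cut. View a nonzero $p\in\mathrm{Pf}(\Sigma_2)$ as an operator defined on the Fock space of the cut. Its kernel is invariant under $c(g)$ whenever $g$ is the restriction to the cut of an element of $L(0)$.

These restrictions are dense. Indeed, if $g'$ annihilates all of them, then $(g',0)\in L(0)$. This is the boundary value of a holomorphic section vanishing on a circle, so $g'=0$. By irreducibility, $p$ is injective, and contraction with it kills no nonzero vector. $\square$

Now let $\Sigma$ be closed. For a parametrized disc $D\subset\Sigma$, put $\mathrm{Pf}_D=\mathrm{Pf}(\Sigma\setminus D^\circ)\otimes\mathrm{Pf}(D)$. If $D$ and $D'$ are disjoint, cutting out both identifies $\mathrm{Pf}_D$ with $\mathrm{Pf}_{D'}$, by Lemma 2.3. These identifications compose correctly for three pairwise disjoint discs, since contraction is associative.

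Restrict to discs of small area, so that any four are disjoint from some fifth. Identify two arbitrary lines $\mathrm{Pf}_D$ and $\mathrm{Pf}_{D'}$ through a disc disjoint from both. Comparison with a further disc shows that this is independent of the choice and transitive. The resulting line is $\mathrm{Pf}(\Sigma)$. For any cut of $\Sigma$, removing a small disc from one piece gives an isomorphism $\mathrm{Pf}(\Sigma_2)\otimes\mathrm{Pf}(\Sigma_1)\to\mathrm{Pf}(\Sigma)$. The same comparison shows that it does not depend on the disc.

### 2.3 The Ward identity

For the rest of §2, let $d\ge3$ and $\partial\Sigma\ne\emptyset$. Put
$$M(\xi)=\rho_\Sigma(\xi)+\int_\Sigma\kappa(a\wedge d\xi).$$

**Proposition 2.4.** *For each $p\in\mathrm{Pf}(\Sigma)$ there is a unique choice of vectors $\Psi(a;p)\in\mathrm{Vac}(\Sigma,a)$, smooth in families, such that $\Psi(0;p)=p$ and*
$$\dot\Psi=M(\xi)\Psi\qquad\text{whenever }\dot a=\delta_\xi a. \tag{2.2}$$
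*For each cut, $\Psi(a|_{\Sigma_2};p_2)\circ\Psi(a|_{\Sigma_1};p_1)=\Psi(a;p_2\circ p_1)$.*

*Proof.* We show that (2.2) defines a flat connection on the vacuum lines.

First, $\delta_\xi a=\dot a$ can always be solved for $\xi$, smoothly in families. To see this, extend the data to the capped surface. There the cokernel of $\xi\mapsto\delta_\xi a$ is spanned by forms supported in $D_0$, by unique continuation. Solve modulo these forms, restrict to $\Sigma$, and patch with a partition of unity in the parameters.

Next, invariance of $\kappa$ gives
$$\kappa(\delta_\nu a\wedge d\xi)-\kappa(\delta_\xi a\wedge d\nu)=\kappa(d\xi\wedge d\nu)+\kappa(a\wedge d[\xi,\nu]).$$
Together with (2.1), this yields
$$[M(\xi),M(\nu)]+\int_\Sigma\kappa(\delta_\nu a\wedge d\xi)-\int_\Sigma\kappa(\delta_\xi a\wedge d\nu)=M([\xi,\nu]). \tag{2.3}$$

Let $\mathfrak s=\{\xi:\delta_\xi a=0\}$. By Lemma 2.2 for a constant family, $M(\xi)$ acts on $\mathrm{Vac}(\Sigma,a)$ by a scalar when $\xi\in\mathfrak s$. By (2.3), this scalar vanishes on $[\mathfrak s,\mathfrak s]$. A holomorphic $\mathrm{SO}(d,\mathbb C)$-bundle over a noncompact Riemann surface is trivial [Gr]. Applying this to a neighbourhood of $\Sigma$ gives $\mathfrak s\cong\mathcal O(\Sigma)\otimes\mathfrak g_{\mathbb C}$, where $\mathcal O(\Sigma)$ denotes the holomorphic functions that are smooth up to the boundary. This Lie algebra is perfect, because $d\geq3$. So $M(\mathfrak s)$ annihilates the vacuum line.

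By Lemma 2.2, $\partial_t-M(\xi)$ is therefore a connection on the vacuum lines, independent of the choice of $\xi$. Consider a family with $\partial_ta=\delta_\xi a$ and $\partial_ra=\delta_\nu a$. Equality of mixed derivatives shows that $\chi=\partial_t\nu-\partial_r\xi-[\xi,\nu]$ lies in $\mathfrak s$. By (2.3), the curvature is $-M(\chi)$, which vanishes on the vacuum line. The space of all $a$ is convex, so parallel transport along $t\mapsto ta$ gives the unique $\Psi$. It is smooth in all data.

For a cut, solve $\delta_\xi(ta)=a$ on $\Sigma$ and restrict $\xi$ to both pieces. The integrals in $M(\xi)$ add up, and the operators on the cut circles cancel. So the contraction satisfies (2.2) on $\Sigma$, with initial value $p_2\circ p_1$. $\square$

For $A\in\Omega^1(\Sigma,\mathfrak g)$, define
$$Z(\Sigma,A;p)=\exp\Big(-\tfrac12\int_\Sigma\kappa(A^{1,0}\wedge A^{0,1})\Big)\,\Psi(A^{0,1};p).$$
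The map $p\mapsto Z$ is an even isomorphism onto the vacuum line, and it is again multiplicative under cuts.

Suppose that $\dot A=-d\xi+[\xi,A]$ with $\xi$ real. The exponent then has derivative $\frac12\int\kappa((A^{1,0}-A^{0,1})\wedge d\xi)$. So (2.2) becomes
$$\dot Z=\Big(\rho_\Sigma(\xi)+\tfrac12\int_\Sigma\kappa(A\wedge d\xi)\Big)Z. \tag{2.4}$$

### 2.4 Moving the boundary

Consider a boundary motion. Lemma 2.2 with $a=0$ shows, in any rank, that there are nowhere vanishing sections $p_t\in\mathrm{Pf}(\Sigma_t)$ with $\dot p=\rho_\Sigma(K_{u,0})p$. We call them *parallel*. Let $\epsilon=1$ if the moving circle is outgoing and $\epsilon=-1$ if it is incoming.

**Proposition 2.5.** *Let $p_t$ be parallel, and write $z^*A=A_\theta d\theta+A_tdt$. Then $Z_t=Z(\Sigma_t,A;p_t)$ satisfies*
$$\dot Z=\Big(\rho_\Sigma(K_{u,\eta})+\tfrac\epsilon2\int\kappa(\eta,A_\theta)\,d\theta\Big)Z,\qquad\eta=uA_\theta-A_t .$$

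*Proof.* The statement is local in $t$, so we may assume that the larger surface has boundary. For any $a$, Lemma 2.2 gives $\dot\Psi=(\rho_\Sigma(K_{u,\eta})+q(a))\Psi$, with a scalar $q(a)$ and $q(0)=0$. Here $\eta=-a(W)=(u-\bar u)a_\theta$, where $a_\theta=a(\partial_\theta z)$.

Vary $a$ on the larger surface by $\partial_ra=\delta_\xi a$. Comparing mixed derivatives of $\Psi$ gives, on the vacuum line,
$$\partial_rq=\partial_tM(\xi)-\rho_\Sigma(\partial_r\eta)-[\rho_\Sigma(K_{u,\eta}),\rho_\Sigma(\xi)].$$
We have $\partial_r\eta=d\xi(W)-[\eta,\xi]$. By (0.1), the terms involving $\rho$ therefore cancel.

For a $2$-form $\beta$, the derivative of $\int_{\Sigma_t}\beta$ is $\epsilon\int\beta(\partial_\theta,W)d\theta$. The scalar terms thus give
$$\partial_rq=\epsilon\int\big(\kappa(a_\theta,d\xi(W))+\kappa(\eta,\xi')-\kappa(\eta,\xi')\big)d\theta=\epsilon\int\kappa(a_\theta,\partial_r\eta)\,d\theta .$$
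The last step uses $[a_\theta,\eta]=0$. Since $\eta$ is a fixed scalar multiple of $a_\theta$, we obtain $q=\frac\epsilon2\int\kappa(a_\theta,\eta)d\theta$.

For $a=A^{0,1}$, we have $A^{1,0}(W)=0$, so $\eta=-A(W)=uA_\theta-A_t$. The exponent in $Z$ contributes $\frac\epsilon2\int\kappa(A^{1,0}_\theta,\eta)d\theta$. Adding this to $q$ gives the claim. $\square$

## 3. The conformal connection

In this section we give the precise definitions, and prove Theorem B and the implication (a)$\Rightarrow$(d).

### 3.1 Definitions

Let $\mathfrak S$ be a spinor bundle. For $\phi:\Sigma\to X$, let $\mathfrak S(\partial\phi)$ be the tensor product of the $\mathfrak S_\gamma$ over the outgoing boundary loops and the $\mathfrak S_\gamma^*$ over the incoming ones. The connection on $E$ makes $\phi^*E_{\mathbb C}$ a holomorphic bundle.

**Definition 3.1.** A *conformal connection* consists of even linear maps $V(\Sigma,\phi):\mathrm{Pf}(\Sigma)\to\mathfrak S(\partial\phi)$, for all spin surfaces $\Sigma$ and smooth maps $\phi$. They must be natural under isomorphisms and continuous in smooth families, and satisfy the following.

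(C1) If $\partial\Sigma\ne\emptyset$, then $V(\Sigma,\phi)$ is an isomorphism onto the space annihilated by the boundary values of holomorphic sections of $\mathbb S_\Sigma\otimes\phi^*E_{\mathbb C}$.

(C2) For every cut, $V(\Sigma_2,\phi)(p_2)\circ V(\Sigma_1,\phi)(p_1)=V(\Sigma,\phi)(p_2\circ p_1)$.

**Definition 3.2.** A conformal connection is *compatible* with a fusion product if there are bounded even operators $Y(u,\gamma):\mathfrak S_{\gamma_0}\to\mathfrak S_{\gamma_1}$, for all smooth paths $\gamma$ in $LX$ and all $u$ with $\operatorname{Im}u\ge0$, as follows. They are multiplicative under subdivision of the time interval and unitary for real $u$. They satisfy (F1) and (F2) of Proposition 1.4, and:

(F3) Consider a boundary motion with $\operatorname{Im}u\ge0$, a map $\phi$ on the larger surface, and a parallel section $p_t$. Put $V_t=V(\Sigma_t,\phi)(p_t)$ and $Y=Y(u,\phi\circ z)$. Then $V_1=YV_0$ if the moving circle is outgoing, and $V_0=V_1\circ Y$ if it is incoming.

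If $u$ is supported in $[0,\pi]$, the motion attaches a bigon along an interval. Conditions (F2) and (F3) then form the gluing law along intervals. For real $u$, condition (F3) is covariance under reparametrization of the boundary. The operators $Y(0,\gamma)$ form a unitary parallel transport, which preserves fusion by (F1).

### 3.2 The construction

*Proof of Theorem B.* Take $\mathfrak S$, $\Upsilon$ and $Y$ from §1. Let $\partial\Sigma\ne\emptyset$. Since $G$ is $2$-connected, $\phi$ has a lift $s:\Sigma\to Q$, and any two lifts are homotopic through lifts. Define
$$V(\Sigma,\phi)(p)=Z(\Sigma,s^*\omega;p)\otimes b(s). \tag{3.1}$$

We check that this is independent of $s$. Let $s_r$ be a path of lifts, and put $\xi=-\omega(\partial_rs)$ and $A=s^*\omega$. Then $\partial_rA=-d\xi+[\xi,A]$. By (1.1) and (1.2), $\nabla_rb(s)=-\frac12\int_\Sigma\kappa(\xi,dA)\,b(s)$. Combining this with (2.4) and Stokes' theorem gives
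$$\nabla_r(Z\otimes b)=\Big(\rho_\Sigma(\xi)-\tfrac12\int_{\partial\Sigma}\kappa(\xi,A)\Big)(Z\otimes b).$$
This is the vertical transport equation (1.3) on each outgoing circle, and its dual on each incoming circle. So (3.1) is a well-defined vector in $\mathfrak S(\partial\phi)$.

Naturality, continuity and (C1) hold by construction. Condition (C2) holds because $Z$ and $b$ are multiplicative. For closed $\Sigma$, define $V$ on $\mathrm{Pf}_D$ by contracting the vectors of $\Sigma\setminus D^\circ$ and $D$. The bordered case of (C2) shows that this respects the identifications of §2.2, and that (C2) holds for closed surfaces too.

In a boundary motion, a fundamental chain of $\Sigma_t$ is obtained from one of $\Sigma_0$ by adding $\epsilon$ times the cylinder. So $b(s|_{\Sigma_t})$ is parallel. By Proposition 2.5, $V_t$ solves $\mathcal D_tV=0$ on an outgoing circle, and the dual equation on an incoming one. In the first case, uniqueness of solutions gives (F3). In the second, (F3) holds because the pairing of $V_t$ with a solution of $\mathcal D_t\psi=0$ is constant. Conditions (F1) and (F2) are Proposition 1.4.

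Two choices of $b$ that agree on cycles differ by the coboundary of a $\mathrm U(1)$-valued $1$-cochain. Evaluating this cochain on loops gives an isomorphism of the bundles $\mathfrak T$ that preserves $\nabla$, $\tau$ and all $b(s)$. So the resulting data are isomorphic.

Conversely, an isomorphism $(\mathfrak S,V)\cong(\mathfrak S',V')$ induces an isomorphism $\mathfrak T\cong\mathfrak T'$. By (3.1), it carries $b(s)$ to $b'(s)$ for bordered surfaces. Cutting out a disc shows that $b(s)=b'(s)$ for closed surfaces. Small spheres then give $\Theta=\Theta'$. Every $2$-cycle is homologous to a sum of closed surfaces, so $b=b'$ on cycles. $\square$

### 3.3 Small ranks

*Proof of (a)$\Rightarrow$(d).* For $d\ge3$, apply Theorem B to a geometric string structure, which exists by §1.2.

For $d=1$, the bundle $E$ and its connection are trivial. Take $\mathfrak F$, $\Upsilon_0$, the inclusions $\mathrm{Pf}(\Sigma)\subset\mathfrak F_\Sigma$, and the evolution $U^0$ of $\rho(K_{u,0})$.

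For $d=2$, apply Theorem B to $E\oplus\mathbb R^3$ with the stabilized spin structure, obtaining $\mathfrak S',\Upsilon',V',Y'$. Let $\mathfrak S\subset\mathfrak S'$ be the subbundle annihilated by the negative modes of $\mathbb R^3$. Then $\mathfrak S'=\mathfrak S\otimes\mathfrak F^{(3)}$, and Lemma 1.1 gives a fusion product on $\mathfrak S$.

The vacuum line of a direct sum is the tensor product of the vacuum lines. So for bordered surfaces we can define $V$ by $V'(p\otimes p')=V(p)\otimes p'$. It satisfies (C1), and (C2) follows from Lemma 2.3. It extends to closed surfaces as before.

In spin frames of $E$, equation (1.3) splits, so $Y'=Y\otimes U^0$. Thus (F3) is inherited from $V'$. The proofs of (F1) and (F2) apply unchanged in these frames. $\square$

## 4. The string condition

It remains to show that (b) and (c) each imply (a), since (d) contains both. We may assume that $X$ is connected.

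### 4.1 A criterion

**Lemma 4.1.** *Let $E$ be oriented, and let $\mathfrak S$ be a spinor bundle with line bundle $\mathfrak T$.*

*(i) Suppose that $d\ge2$ and that the parity of $\mathfrak T$ is additive under concatenation of based loops of frames. Then $E$ has a spin structure $Q$ such that $\mathfrak T$ is even over $LQ$.*

*(ii) Suppose in addition that $d\ge5$, and let $G\subset Q$ be a fibre. If some $x\in H^3(Q;\mathbb Z)$ agrees up to sign with $c_1(\mathfrak T)$ on $\pi_3(G)=\pi_2(\Omega G)$, then $\frac12p_1(E)=0$.*

*Proof.* (i) The parity is a homomorphism $\pi_1(\mathrm{SO}(E))\to\mathbb Z_2$. Let $g$ be the loop of rotations in a plane. Then $gH^+\cap H^-$ is one-dimensional, so implementers of $g$ are odd [L, §0.3]. The homomorphism is therefore nontrivial on a fibre, and the corresponding double cover is the required spin structure.

(ii) Over loops in the fibre, $\mathfrak T$ is the line bundle of the implementer extension or its dual. Its Chern class is a generator [L, §1.3]. So $x$ restricts to a generator of $H^3(G;\mathbb Z)$. In the Serre spectral sequence of $Q\to X$, this generator transgresses to $\pm\frac12p_1(E)$. Since it extends over $Q$, its transgression vanishes. As $G$ is $2$-connected, no other differential enters $H^4(X;\mathbb Z)$, and hence $\frac12p_1(E)=0$. $\square$

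### 4.2 Fusion products

*Proof of (b)$\Rightarrow$(a).* Suppose that $E$ is not orientable along some loop, which we may take to be $\gamma_{12}$. Then $\mathfrak S_{\gamma_{12}}$ has an odd unitary self-intertwiner. Through $\mathfrak S_{\gamma_{21}}\boxtimes\mathfrak S_{\gamma_{12}}\cong\mathfrak S_{\gamma_{11}}$, it induces an odd bimodule automorphism of $\mathfrak S_{\gamma_{11}}$. But this bimodule is $\mathfrak F$ up to parity, and its bimodule automorphisms are scalars. So $E$ is orientable, which settles the case $d=1$.

Let $d\ge2$. Since $\tau$ is even, Lemma 4.1(i) applies. By Lemma 1.1, we may stabilize and assume $d\ge5$. Then $\mathfrak T$ and $\tau$ form a bundle gerbe on $Q$ whose cover is the based path fibration. The loop suspension of its Dixmier–Douady class is $\pm c_1(\mathfrak T|_{\Omega Q})$. Now apply Lemma 4.1(ii). $\square$

### 4.3 Conformal connections

*Proof of (c)$\Rightarrow$(a).* Suppose that $E$ is not orientable along $\gamma$. Map an annulus to $X$ by projecting onto $\gamma$. An odd self-intertwiner of $\mathfrak S_\gamma$ preserves the space in (C1), so this space is not a homogeneous line. Hence $E$ is orientable. Replacing $\mathfrak S$ by $\mathfrak S\otimes\mathfrak F^{(k)}$ and $V$ by $p\otimes p'\mapsto V(p)\otimes p'$, we may assume $d\ge5$.

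For a bordered surface and a map $s$ into the oriented frame bundle, we now use (3.1) to *define* $b(s)$. By (C1), it is a nonzero even element of $\bigotimes_{\rm out}\mathfrak T\otimes\bigotimes_{\rm in}\mathfrak T^*$. It may depend on the conformal structure. It is continuous in smooth families, and it is multiplicative under cuts by (C2), Lemma 2.3 and Proposition 2.4.

Fix a frame $q_0$. Let $\Lambda$ be the space of paths $\sigma:[-1,1]\to\mathrm{SO}(E)$ from $q_0$ to $q_0$ that are flat at the ends. We view $\sigma$ as the loop on the unit circle that equals $\sigma(\operatorname{Re}z)$ for $\operatorname{Im}z>0$ and $q_0$ elsewhere.

For $n\ge2$, let $\mathcal I(n)$ be the convex space of $n$ disjoint closed intervals in $(-1,1)$, in increasing order. Put $\mathcal I(1)=\{\mathrm{id}\}$ and $\mathcal I(0)=\emptyset$. This non-unital $A_\infty$-operad acts on $\Lambda$ by concatenation.

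For $o\in\mathcal I(n)$, let $\Sigma_o$ be the unit disc with the open discs having these intervals as diameters removed. Give it the spin structure of the plane, and parametrize all circles clockwise by translating and dilating the unit circle. Given $\sigma_1,\dots,\sigma_n$, define
$$s(z)=\begin{cases}o(\sigma_1,\dots,\sigma_n)(\operatorname{Re}z),&\operatorname{Im}z>0,\\ q_0,&\operatorname{Im}z\le0.\end{cases}$$
This map is smooth on $\Sigma_o$, by flatness. Its incoming loops are the $\sigma_i$, and its outgoing loop is their concatenation. So $b(s)$ is an even isomorphism
$$\mathfrak T_{\sigma_1}\otimes\dots\otimes\mathfrak T_{\sigma_n}\longrightarrow\mathfrak T_{o(\sigma_1,\dots,\sigma_n)}. \tag{4.1}$$
It is continuous in all arguments, because continuity on a Fréchet manifold can be tested on smooth curves [KrM, Thm. 4.11]. Composition in $\mathcal I$ corresponds exactly to gluing these surfaces and maps. Hence the isomorphisms (4.1) are strictly compatible with composition.

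By (4.1), Lemma 4.1(i) applies and gives a spin structure $Q$. From now on we take $\Lambda$ to consist of paths in $Q$. The nonzero vectors $\mathfrak T^\times$ then form an $\mathcal I$-algebra, and $\mathfrak T^\times\to\Lambda$ is a morphism of $\mathcal I$-algebras with fibre $\mathbb C^\times$.

In both algebras, all left and right translations are weak equivalences. By the recognition principle, a non-unital $A_\infty$-space with this property is naturally the loop space of its classifying space ([Ma]; see [Lu, §5.4.3] for units). So $\mathfrak T^\times\to\Lambda$ is the looping of a map $Q'\to Q$ with homotopy fibre $K(\mathbb Z,2)$.

The connecting homomorphism $\pi_3(Q)\to\mathbb Z$ of this fibration is $\pm c_1(\mathfrak T)$. It therefore maps $\pi_3(G)$ onto $\mathbb Z$. The $G$-action on $Q$ shows that $\pi_1(Q)$ acts trivially on the image of $\pi_3(G)$, and hence on $\mathbb Z$. So the fibration is principal. Its class $x\in H^3(Q;\mathbb Z)$ satisfies the hypothesis of Lemma 4.1(ii), and $E$ is string. This completes the proof of Theorem A. $\square$
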